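\documentclass{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm, mathtools}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\title{Closed Points of Hecke Categories and Fomin--Kirillov Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ov}{\overline}
\newcommand{\bx}{\boxtimes}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
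\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\FT}{FT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The homotopy category of Soergel bimodules for a symmetric group is expected to be governed by the Hilbert scheme of points in the plane, with two-sided cells as the torus fixed points.
For an arbitrary finite Coxeter group, we prove that the closed points of the tensor triangular spectrum of this category are the two-sided cells.
We show that each closed point carries a finite Hopf algebra in the Drinfeld center of Lusztig's asymptotic category, whose Euler characteristic gives the Schur elements of the cell.
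For the cells of $G_2$, $F_4$, and $E_8$ with Lusztig groups $S_3$, $S_4$, and $S_5$, we obtain the Nichols algebras of Fomin--Kirillov type of dimensions $12$, $576$, and $8294400$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Soergel Bimodules}

Let $(W,S)$ be a finite Coxeter system of rank $r$, and let $\fh$ be its complexified geometric representation.
Write $\cA$ for the category of Soergel bimodules over $R = \Sym(\fh^*)$. Our object of study is
\[ D \coloneqq K^b \cA, \]
the mixed derived category of Achar--Riche--Vay \cite{ARV}. It is a rigid monoidal triangulated category, with product $\star$.

When $W = S_n$, Gorsky, Negu\c{t}, and Rasmussen \cite{GNR} proposed that $D$ lives over the Hilbert scheme of $n$ points in $\C^2$, with the full twist acting as $\mathcal{O}(1)$.
One feature of this picture is now known in all types: the full twist implements Serre duality on $D$, and even relative Serre duality. This was proved in increasing generality by Gorsky--Hogancamp--Mellit--Nakagane \cite{GHMN}, Ho--Li \cite{HL}, and Sandvik \cite{San}.
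It is then natural to ask for the space on which this duality takes place.

\subsection{Closed Points}

There is an intrinsic candidate, namely the spectrum of prime thick ideals of $D$ in the sense of Balmer \cite{Bal} and Nakano--Vashaw--Yakimov \cite{NVY}. Its closed points are the minimal primes.

\begin{theorem}\label{thm:intro_points}
The closed points of the spectrum of $D$, and the minimal nonzero thick ideals of $D$, are both in canonical bijection with the two-sided Kazhdan--Lusztig cells of $W$.
\end{theorem}

We next describe $D$ at these points. For a commutative local ring $A$ with residue field $k$, the basic invariant is the Hopf algebra $\operatorname{Tor}^A(k,k)$. If $A$ is regular, it is an exterior algebra.
The point attached to a cell $\cc$ has a residue object $\kappa \in D$, and the role of $k$-vector spaces is played by the Drinfeld center $\cZ(\cJ_\cc)$ of Lusztig's asymptotic category. This center is braided but usually not symmetric, which leaves room for much more interesting algebras.

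\begin{theorem}\label{thm:intro_hopf}
For each two-sided cell $\cc$, the cohomology of $\kappa \star \kappa$ defines a connected bigraded Hopf superalgebra $\fB_\cc$ of finite length in $\cZ(\cJ_\cc)$.
On an irreducible representation $E$ belonging to $\cc$, the Euler characteristic of $\fB_\cc$ acts by $(1-v^2)^r$ times the Schur element of $E$, normalized to have lowest term $1$.
\end{theorem}

If only one representation $E$ belongs to $\cc$, then $\fB_\cc$ is an exterior algebra on $r$ generators. This yields a case-free hook length formula $\dim E = |W|/(h_1 \cdots h_r)$.

At the other extreme are the cells in types $G_2$, $F_4$, and $E_8$ to which Lusztig attaches the groups $S_3$, $S_4$, and $S_5$.
For them we meet algebras from a quite different source. In their work on Schubert calculus, Fomin and Kirillov \cite{FK} introduced a quadratic algebra $\cE_n$ with one generator for each transposition in $S_n$. For $n = 3,4,5$ its Hilbert series is
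\begin{equation}\label{eq:pn}
p_3(t) = [2]^2[3], \qquad p_4(t) = [2]^2[3]^2[4]^2, \qquad p_5(t) = [4]^4[5]^2[6]^4,
\end{equation}
where $[m] = 1 + t + \dots + t^{m-1}$.

\begin{theorem}\label{thm:intro_fk}
For these three cells, $\fB_\cc$ is a Nichols algebra over $S_n$ with Hilbert series $p_n$.
In type $G_2$ it is $\cE_3$, and in type $E_8$ it is $\cE_5$ up to a cocycle twist.
In type $F_4$ it is either $\cE_4$ up to a cocycle twist, or the Nichols algebra of the same dimension attached to the $4$-cycles.
\end{theorem}

The precise statements are Theorems \ref{thm:points}, \ref{thm:hopf}, and \ref{thm:fk}.
Here is how they relate to earlier work.
\begin{enumerate}
\item The category $\cJ_\cc$ is due to Lusztig \cite{Lu1}. Its rigidity for all finite Coxeter groups was proved by Elias and Williamson \cite{EW2}.
The closest earlier results are those of Kildetoft, Mackaay, Mazorchuk, Miemietz, Tubbenhauer, Zhang, and Zimmermann \cite{KMMZ, MMMTZ}, who relate the simple quotients of the additive category $\cA$ to $\cJ_\cc$. The Hopf algebra $\fB_\cc$ records the derived information that these quotients discard.
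\item In type $A$, the structure of $D$ at a cell has been studied through categorified Young symmetrizers, by Hogancamp \cite{Hog} and Elias--Hogancamp \cite{EH}. Their endomorphism rings are compared with charts of flag Hilbert schemes in \cite{GNR}.
In general type, Bonnaf\'e and Rouquier \cite{BR} study a related picture, in which families of representations are torus fixed points of a Calogero--Moser space. Product formulas for dimensions appear there at the smooth fixed points.
\item For $n \leq 5$, the algebra $\cE_n$ is a Nichols algebra. This is due to Milinski and Schneider \cite{MS} for $n \leq 4$ and to Gra\~na for $n=5$; see \cite{GHV}.
To our knowledge, the finite dimensionality of this Nichols algebra for $n = 5$ was known only through machine computation. Our proof of its finiteness involves no computation inside the algebra. It comes from the finite global dimension of the Hecke category of $E_8$.
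\item The match between \eqref{eq:pn} and unipotent degrees can be read off from published tables, and we claim no priority for the numerical observation. It may well have been made before, but we know of no reference and of no explanation.
\end{enumerate}

The construction of $\fB_\cc$ follows Assmus' construction for local rings \cite{Ass}, in the form used by Adams for flat ring spectra \cite{Ada}. The required flatness comes from a projectivity theorem of \cite{KMMZ}.

We should be clear about what is not proved. We do not classify the non-closed points of the spectrum. The last step in the proof of Theorem \ref{thm:intro_fk}, generation in degree one, uses the known Hilbert series. Nothing here decides whether $\cE_6$ is finite-dimensional.

\section{Hecke Categories}

\subsection{Soergel Bimodules and Cells}

We place $\fh^*$ in degree $2$, and set $M(1)^n = M^{n+1}$ and $\gdim M = \sum_n v^n\dim M^n$. We write $\Hom^\bullet(X,Y) = \bigoplus_n \Hom(X,Y(n))$.
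The indecomposable objects of $\cA$ are the $B_w(n)$, and the left and right dual of $B_w$ is $B_w^\vee = B_{w^{-1}}$.

The Grothendieck ring of $D$ is the Hecke algebra $\cH$, with $v = [R(-1)]$. By \cite{EW1}, the classes $C_w = [B_w]$ form the Kazhdan--Lusztig basis. Write $C_xC_y = \sum_z h_{x,y}^z C_z$. The $h_{x,y}^z$ lie in $\N[v^{\pm 1}]$ and are invariant under $v \mapsto v^{-1}$.
Let $\tau$ be the standard trace of $\cH$, so that $\tau(1)=1$ and $\tau(C_s) = v$ for $s \in S$. By \cite{Soe, EW1}, for $X \in D$,
\begin{align}
\sum_i (-1)^i \gdim \Hom^\bullet(B_x, X[i]) &= (1-v^2)^{-r}\, \tau(C_{x^{-1}}[X]), \label{eq:hom}\\
\gdim \Hom^\bullet(B_x,B_y) &\in \delta_{x,y} + v\N[[v]]. \label{eq:positive}
\end{align}

Write $x \preceq y$ if a shift of $B_y$ is a summand of $B \star B_x \star B'$ for some $B,B' \in \cA$. The equivalence classes of this preorder are the two-sided cells, and $\{e\}$ is the least one.
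Fix a cell $\cc$. Let $a$ be the value of Lusztig's $a$-function on $\cc$, and let $\cD \subseteq \cc$ be the set of Duflo involutions.
We need the following facts from \cite[Chapters 13--15 and 18--20]{Lu2}.
\begin{enumerate}
\item[(J1)] We have $\cc = \cc^{-1}$. For $z \in \cc$, each $h_{x,y}^z$ has degree at most $a$. Moreover $\tau(C_z) \in v^a\Z[v]$, and its coefficient of $v^a$ is $1$ if $z \in \cD$ and $0$ otherwise.
\item[(J2)] Let $\gamma_{x,y}^z$ be the coefficient of $v^a$ in $h_{x,y}^z$. The rule $t_xt_y = \sum_{z\in\cc} \gamma_{x,y}^z t_z$ defines a ring $J$ with basis $(t_x)_{x \in \cc}$. The $t_d$ for $d \in \cD$ are orthogonal idempotents with sum $1$, and $t_x \mapsto t_{x^{-1}}$ is an anti-automorphism. The form $\tau_J$ sending $t_x$ to $1$ for $x \in \cD$ and to $0$ otherwise satisfies $\tau_J(t_xt_y) = \delta_{x,y^{-1}}$.
\item[(J3)] There is a ring homomorphism $\phi : \cH \to J[v^{\pm 1}]$ such that, for $x,z \in \cc$, the coefficient of $C_z$ in $hC_x$ equals the coefficient of $t_z$ in $\phi(h)t_x$.
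\item[(J4)] The algebra $\C \otimes J$ is semisimple. Let $\Irr(\cc)$ be the set of its simple modules. Pulling back along $\phi$, for all cells, gives each simple $\C(v) \otimes \cH$-module exactly once.
\end{enumerate}
We write $\chi_E$ for the character of $E$ on either algebra. The \emph{Schur elements} $s_E$ and the constants $f_E$ are defined by
\[ \tau = \sum_E \frac{\chi_E}{s_E} \qquad\text{and}\qquad \tau_J = \sum_{E \in \Irr(\cc)} \frac{\chi_E}{f_E}. \]

We also use one case of the relative hard Lefschetz theorem \cite{EW2}. Let $\rho \in \fh^*$ be dominant regular.
\begin{enumerate}
\item[(HL)] Multiplication by $\rho^a$ between the two factors of $B_x \star B_y$ maps the multiplicity space of $B_z(a)$ isomorphically onto that of $B_z(-a)$.
\end{enumerate}

Finally, put $P = \bigoplus_{x \in \cc} B_x$. Then $P^\vee \cong P$. By (J2), each $B_x$ with $x \in \cc$ is a summand of a shift of $P \star P$.

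\subsection{Modules}

A \emph{module} will mean a finitely generated $\C$-linear functor $M$ from $\cA^{\mathrm{op}}$ to vector spaces. Equivalently, it is a finitely generated graded module over the noetherian algebra $\End^\bullet(\bigoplus_w B_w)$. We put $M^\bullet(X) = \bigoplus_n M(X(-n))$.
We identify $\cA$ with the category of projective modules, and write $L_w$ for the simple quotient of $B_w$.

\begin{lemma}\label{lem:gldim}
Every module has finite projective dimension. Hence $D$ is the bounded derived category of modules.
\end{lemma}
\begin{proof}
Let $R_y$ be the standard bimodule of $y \in W$, and put $N_y = \Hom(-,R_y)$.
The bimodule $B_w$ has a $\nabla$-flag in which a shift of $R_w$ occurs once, and all other subquotients are shifts of $R_y$ with $y < w$ in the Bruhat order.
By \cite[Theorem 5.15]{Soe}, if $B \in \cA$ and $N$ has a $\nabla$-flag, then $\Hom^\bullet(B,N)$ is a free right $R$-module whose graded rank is additive in the subquotients of $N$.
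So the module $B_w$ has a corresponding filtration by shifts of the $N_y$. By induction, each $N_w$ has finite projective dimension.

The Koszul complex shows that the same holds for $N_w \otimes_R \C$. This module has finite length. A shift of $L_w$ occurs in it once, and its other composition factors are shifts of $L_z$ with $z > w$. By descending induction, each $L_w$ has finite projective dimension.
In view of \eqref{eq:positive}, this bounds the length of every minimal projective resolution.
\end{proof}

The product $\star$ on $\cA$ extends to a right exact monoidal product $\bx$ on modules. For $B,B' \in \cA$, rigidity gives
\begin{equation}\label{eq:day}
(B \bx M \bx B')(X) = M(B^\vee \star X \star B'^\vee).
\end{equation}
Thus $B \bx -$ and $- \bx B$ are exact, and $\star$ on $D$ is the derived functor of $\bx$.
For bounded complexes of modules $X$ and $Y$, there is a natural and associative map
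\[ \lambda : X \star Y \to X \bx Y \]
in $D$. It is invertible when $X$ or $Y$ is a complex of projectives.

\subsection{Residue Objects}

Consider the ideals of morphisms in $\cA$ which are stable under shifts and under $\star$ on both sides, and which contain no $\id_{B_x}$ with $x \in \cc$. Let $\cI$ be their sum. Since $\End(B_x) = \C$, it is again such an ideal.
It contains $\id_{B_y}$ for $y \not\preceq \cc$, and it contains all multiples of $W$-invariant polynomials of positive degree.
So $\ov{\cA} = \cA/\cI$ has finite-dimensional graded Hom spaces. Let $\ov{\cA}_\cc \subseteq \ov{\cA}$ be the full subcategory of sums of shifts of the $B_x$ with $x \in \cc$. It is stable under $\star$ by all objects of $\ov{\cA}$.

For $X \in \cA$, let $\ov{X}$ be the module $\Hom_{\ov{\cA}}(-,X)$. We use the same notation for complexes. The \emph{residue object} of $\cc$ is
\[ \kappa = \kappa_\cc \coloneqq \ov{R}. \]
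Let $\eta : R \to \kappa$ be the quotient map.

\begin{lemma}\label{lem:kappa}
For $X \in K^b\cA$, there are natural isomorphisms $\kappa \star X \cong \ov{X} \cong X \star \kappa$.
They make $\kappa$ a commutative algebra, with unit $\eta$, in the Drinfeld center $\cZ(D)$ of the monoidal category $D$.
\end{lemma}
\begin{proof}
The adjunction isomorphisms of $\cA$ preserve $\cI$. By \eqref{eq:day}, $\kappa \bx X = \ov{X} = X \bx \kappa$ as quotients of $X \in \cA$.
By right exactness, the surjections $M \to \kappa \bx M$ and $M \to M \bx \kappa$ have the same kernel for every module $M$.
Hence there is a unique isomorphism $b_M : \kappa \bx M \to M \bx \kappa$ under $M$, and a unique isomorphism $m : \kappa \bx \kappa \to \kappa$ under $R$.
By uniqueness, $(\kappa,b,m)$ is a commutative algebra in the center of the category of modules.

In $D$, put $\mu = m \circ \lambda$, and put $\sigma_X = \lambda^{-1} \circ b_X \circ \lambda$ for a complex of projectives $X$.
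The axioms to be checked are equalities of morphisms with target $Y \star \kappa$, for some complex of projectives $Y$.
They can be tested after composing with the isomorphism $\lambda : Y \star \kappa \to Y \bx \kappa$. By naturality and associativity of $\lambda$, they then follow from the axioms for $(\kappa,b,m)$.
\end{proof}

All half-braidings in this paper are understood to commute with the shift functors.

\subsection{Asymptotic Categories}

Let $\cT$ be the Serre quotient of the category of $\ov{\cA}$-modules by those $M$ with $M^\bullet(P) = 0$.
Restriction identifies $\cT$ with the category of finite-dimensional $\ov{\cA}_\cc$-modules. Its projective objects form the category $\ov{\cA}_\cc$, and its simple objects are the $L_x(n)$ with $x \in \cc$.

For an $\ov{\cA}$-module $M$, formula \eqref{eq:day} shows that the conditions $M^\bullet(P) = 0$, $P \bx M = 0$, and $M \bx P = 0$ are equivalent.
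So a morphism $f$ is invertible in $\cT$ if and only if $P \bx f$ is invertible, if and only if $f \bx P$ is invertible.
Consequently $\bx$ descends to a right exact monoidal product on $\cT$ with unit $\kappa$. The endofunctors $P \bx -$ and $- \bx P$ of $\cT$ are exact and faithful.

\begin{lemma}\label{lem:projective}
For every $M \in \cT$, the object $P \bx M \bx P$ is projective in $\cT$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 2]{KMMZ}: in the abelianization of a simple transitive $2$-representation of a fiat $2$-category, a $1$-morphism in the apex sends every object to a projective object.

Forget the gradings. The tensor product of $\ov{\cA}$ with its reverse is fiat. It acts transitively on $\ov{\cA}_\cc$ by left and right multiplication, with apex $\cc \times \cc$.
The maximal proper stable ideal of $\ov{\cA}_\cc$ is unique, so it is homogeneous. The two-sided ideal which it generates in $\ov{\cA}$ has the same restriction to $\ov{\cA}_\cc$. It is therefore zero, by the maximality of $\cI$.
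So the action is simple transitive and the theorem applies. A graded module which is projective as an ungraded module is projective.
\end{proof}

The next two lemmas are close to results of \cite{MMMTZ}. We include proofs in the form that we need.

\begin{lemma}\label{lem:blb}
Let $x,y,z \in \cc$, and write $t_xt_yt_z = \sum_w m_w t_w$. Then in $\cT$,
\[ B_x \bx L_y \bx B_z \cong \bigoplus_{w \in \cc} \ov{B}_w(2a)^{\oplus m_w}. \]
\end{lemma}
\begin{proof}
Call the left side $M$. By \eqref{eq:day}, $\gdim M^\bullet(B_w)$ is the coefficient of $C_y$ in $C_{x^{-1}}C_wC_{z^{-1}}$.
For $w \in \cc$, it is supported in degrees $[-2a,2a]$ by (J1). Its coefficient of $v^{-2a}$ is the coefficient of $t_y$ in $t_{x^{-1}}t_wt_{z^{-1}}$, which equals $m_w$ by (J2).

We claim that $\ov{B}_w^\bullet(B_w)$ is nonzero in degree $4a$. Let $f$ be the endomorphism $b \mapsto \rho^a b \rho^a$ of $B_w$, and choose $d,d' \in \cD$ with $t_{d'}t_w = t_w = t_wt_d$.
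Suppose that $f \in \cI$. Left multiplication by $\rho^a$ commutes with all bimodule maps. So by (HL), composing $f \star B_d$ with an inclusion of $B_w(a)$ and a projection to $B_w(-a)$ shows that $b \mapsto \rho^a b$ lies in $\cI$.
Applying (HL) to $B_{d'} \star B_w$ then gives $\id_{B_w} \in \cI$, which is false. This proves the claim.

By Lemma \ref{lem:projective}, $M$ is a sum of objects $\ov{B}_w(n)$. Such a summand is nonzero in degrees $-n$ and $4a-n$, so $n = 2a$. The multiplicities are read off in degree $-2a$.
\end{proof}

By \eqref{eq:hom} and (J1), for $z \in \cc$ the space $\kappa^\bullet(B_z)$ vanishes below degree $a$. In degree $a$ it vanishes unless $z \in \cD$, in which case it has dimension at most one.
For $d \in \cD$, the identity of $B_d$ gives a nonzero element of $\kappa(B_d \star B_d)$. Since $t_d^2 = t_d$, this forces $\kappa^\bullet(B_d) \neq 0$ in degree $a$.
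Thus $\kappa$ has the following quotient in $\cT$:
\[ U \coloneqq \bigoplus_{d \in \cD} L_d(-a). \]
As for any quotient of the unit under a right exact product, $U \bx U \cong U$. We write $\hd M$ for the largest semisimple quotient of $M \in \cT$.

\begin{lemma}\label{lem:head}
For $M \in \cT$, the quotient $M \to U \bx M \bx U$ is $\hd M$. Moreover, for $x,y \in \cc$,
\[ L_x(-a) \bx L_y(-a) \cong \bigoplus_{z \in \cc} L_z(-a)^{\oplus \gamma_{x,y}^z}. \]
\end{lemma}
\begin{proof}
Lemma \ref{lem:blb} gives
\begin{equation}\label{eq:bub}
B_x \bx U \bx B_y \cong \bigoplus_z \ov{B}_z(a)^{\oplus \gamma_{x,y}^z}.
\end{equation}
Using this twice, and comparing with Lemma \ref{lem:blb}, we find $P \bx (U \bx B_y \bx U) \bx P \cong P \bx L_y \bx P$.
So $U \bx B_y \bx U$ is a nonzero quotient of $\ov{B}_y$, and it surjects onto $L_y$. This surjection becomes invertible after applying the exact faithful functor $P \bx - \bx P$, so it is invertible.
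This proves the first claim for projective $M$. The general case follows by right exactness.

Finally, $L_x \bx L_y \cong U \bx B_x \bx U \bx B_y \bx U$ is the head of \eqref{eq:bub}.
\end{proof}

Let $\cJ = \cJ_\cc \subseteq \cT$ consist of the direct sums of the objects $L_x(-a)$ for $x \in \cc$. It is a semisimple monoidal category with unit $U$ and Grothendieck ring $J$.
The product $L_x \bx L_y$ is the lowest-degree part of $\ov{B_x \star B_y}$. So its multiplicity spaces are those of the summands $B_z(a)$ in $B_x \star B_y$, with associativity inherited from $\star$.
In other words, $\cJ$ is Lusztig's category with truncated convolution \cite{Lu1, EW2}, up to the Verdier duality which exchanges the two extreme truncations. It is rigid by \cite{EW2}. A similar description by Harish-Chandra bimodules is given in \cite{LO}.

\begin{lemma}\label{lem:center}
The functor $\hd$ defines a braided monoidal functor from $\cZ(\cT)$ to the category of $\Z$-graded objects of $\cZ(\cJ)$.
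For $T \in \cZ(\cT)$ and $x \in \cc$, the object $T \bx B_x$ is the projective cover of $(\hd T) \bx L_x$.
\end{lemma}
\begin{proof}
By naturality of the half-braiding and Lemma \ref{lem:head}, we have $T \bx U = U \bx T = \hd T$ as quotients of $T$.
If $M$ is semisimple, then $M = U \bx M = M \bx U$. So $T \bx M = (\hd T) \bx M$ and $M \bx T = M \bx \hd T$.
Thus $\hd T$ inherits a half-braiding with $\cJ$. Write $\hd T = \bigoplus_j T_j(-j)$ with $T_j \in \cJ$. The half-braiding preserves degrees, so it restricts to each $T_j$.
For a second central object $T'$, we have $\hd(T \bx T') = T \bx T' \bx U = \hd T \bx \hd T'$. These identifications are compatible with the half-braidings by naturality.

The object $T \bx B_x$ is a summand of a shift of $T \bx P \bx P \cong P \bx T \bx P$. It is projective by Lemma \ref{lem:projective}, and its head is $T \bx U \bx B_x \bx U = (\hd T) \bx L_x$.
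\end{proof}

\section{Closed Points}

An \emph{ideal} of $D$ is a thick subcategory which is stable under $\star$ on both sides by arbitrary objects. A proper ideal $\cP$ is \emph{prime} if, for all ideals $\cK$ and $\cK'$ with $\cK \star \cK' \subseteq \cP$, one of the two lies in $\cP$.

For a cell $\cc$, let $\cM_\cc$ be the thick subcategory generated by the $\ov{B}_x(n)$ with $x \in \cc$. It is an ideal, and it is generated as an ideal by any one of these objects. We also have the ideal
\[ \cP_\cc \coloneqq \{ X \in K^b\cA : \ov{X} \text{ is acyclic in } \cT \} = \{ X : P \star X \star P \star \kappa = 0 \}. \]

\begin{theorem}\label{thm:points}
The minimal nonzero ideals of $D$ are the $\cM_\cc$, and the minimal prime ideals are the $\cP_\cc$. Distinct cells give distinct ideals.
Every nonzero ideal contains some $\cM_\cc$, and every prime ideal contains some $\cP_\cc$.
\end{theorem}

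The proof rests on two lemmas.

\begin{lemma}\label{lem:dichotomy}
An ideal which is not contained in $\cP_\cc$ contains $\cM_\cc$.
\end{lemma}
\begin{proof}
Let $X \notin \cP_\cc$. The object $P \star X \star P \star \kappa$ is the complex $P \bx \ov{X} \bx P$ of projective objects of $\cT$.
Its cohomology in $\cT$ is nonzero, and it is projective by Lemma \ref{lem:projective}.
A bounded complex of projectives with projective cohomology splits. So this complex is homotopy equivalent, over $\ov{\cA}_\cc$, to a nonzero sum of objects $\ov{B}_x(n)[i]$. Each of them lies in the ideal generated by $X$.
\end{proof}

\begin{lemma}\label{lem:separate}
We have $\bigcap_\cc \cP_\cc = 0$, and $\cM_\cc \subseteq \cP_{\cc'}$ whenever $\cc \neq \cc'$.
\end{lemma}
\begin{proof}
Let $X \neq 0$ be a minimal complex, and let $\cc$ be minimal among the cells of its indecomposable terms.
The terms from other cells vanish in $\ov{\cA}$. So $\ov{X}$ is a nonzero bounded minimal complex of projectives in $\cT$, and it is not acyclic.

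For the second claim, let $x \in \cc$, and let $P'$ and $\kappa'$ be the objects attached to $\cc'$. Consider $P' \star B_x \star \kappa \star P' \star \kappa'$.
If $\cc' \not\preceq \cc$, then $\kappa \star P' = 0$. Otherwise $\cc \not\preceq \cc'$, so $B_x \star \kappa' = 0$. Since $\kappa'$ is central, the product vanishes in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
By Lemma \ref{lem:separate}, $\cM_\cc \cap \cP_\cc = 0$. By Lemma \ref{lem:dichotomy}, every nonzero ideal inside $\cM_\cc$ equals $\cM_\cc$.
Any nonzero ideal fails to lie in some $\cP_\cc$, and then it contains $\cM_\cc$.
Since $\cM_\cc$ lies in $\cP_{\cc'}$ exactly when $\cc' \neq \cc$, the $\cM_\cc$ are distinct and the $\cP_\cc$ are pairwise incomparable.

Suppose that neither $\cK$ nor $\cK'$ lies in $\cP_\cc$. Then both contain $\ov{B}_d$ for $d \in \cD$. The object $\ov{B}_d \star \ov{B}_d \in \cM_\cc$ has $H^0 = \ov{B_d \star B_d} \neq 0$, so it is not in $\cP_\cc$. Hence $\cP_\cc$ is prime.
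A prime containing a finite intersection of ideals contains one of them. So every prime contains some $\cP_\cc$.
\end{proof}

\section{The Hopf Algebra of a Closed Point}

We consider bigraded objects $\bigoplus M_{i,j}$ of $\cZ(\cJ)$. We call $i$ the homological degree and $j$ the internal degree. The braiding of $M_{i,j}$ with $M'_{i',j'}$ is multiplied by $(-1)^{ii'}$.

\begin{theorem}\label{thm:hopf}
There is a bigraded Hopf algebra $\fB = \fB_\cc$ in $\cZ(\cJ)$ with the following properties.
\begin{enumerate}
\item Only finitely many $\fB_{i,j}$ are nonzero. The component $\fB_{0,0}$ is the unit object, and all other components vanish unless $1 \leq i \leq j$.
\item For $x,y \in \cc$, the coefficient of $t_y$ in $[\fB_{i,j}]\,t_x$ is $\dim \Hom_D(\ov{B}_x, L_y(-j)[i])$.
\item The central element $\beta = \sum_{i,j} (-1)^i v^j [\fB_{i,j}]$ of $J[v]$ acts on $E \in \Irr(\cc)$ by the scalar
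\[ \beta_E = (1-v^2)^r\, \frac{v^{2a} s_E}{f_E}. \]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:hook}
Suppose that $\Irr(\cc) = \{E\}$. Then $\cZ(\cJ)$ is the category of vector spaces, and $\fB$ is an exterior algebra on $r$ generators of odd homological degree. Their internal degrees are even, say $2h_1, \dots, 2h_r$, and
\[ s_E = v^{-2a} \prod_{k=1}^r \frac{1-v^{2h_k}}{1-v^2}, \qquad\qquad \dim E = \frac{|W|}{h_1 \cdots h_r}. \]
\end{corollary}

We first set up a K\"unneth formula. If the cohomology modules of $X \in D$ are $\ov{\cA}$-modules, let $H(X)$ be the graded object $\bigoplus_i H^{-i}(X)$ of $\cT$. By Lemma \ref{lem:kappa}, this applies to any product having $\kappa$ as a factor. Taking products of cycles gives natural associative maps
\begin{equation}\label{eq:lax}
H(X) \bx H(Y) \to H(X \star Y).
\end{equation}

Suppose that $X$ is central. Its half-braiding gives isomorphisms $H^{-i}(X) \bx B \cong B \bx H^{-i}(X)$ for $B \in \cA$. These extend to all modules by right exactness, so $H^{-i}(X) \in \cZ(\cT)$.
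Each class in $H^{-i'}(Y)$ is represented by a morphism $B[i'] \to Y$ with $B \in \cA$. Naturality of the half-braiding of $X$ for this morphism shows that \eqref{eq:lax} commutes with the braidings, with the Koszul sign $(-1)^{ii'}$.
Thus $H$ is a lax braided monoidal functor on such central objects.

\begin{lemma}\label{lem:kunneth}
For every $Y \in D$, the composition
\[ \theta_Y : H(\kappa \star \kappa) \bx H(\kappa \star Y) \longrightarrow H(\kappa \star \kappa \star \kappa \star Y) \xrightarrow{\ \kappa \star \mu \star Y\ } H(\kappa \star \kappa \star Y) \]
is an isomorphism.
\end{lemma}
\begin{proof}
It suffices to check this after applying $P \bx -$. Let $K$ be a finite projective resolution of $\kappa$, and put $Q = P \star K$.
By the definition of $\mu$, the map $P \bx \theta_Y$ is the K\"unneth map
\[ H(\ov{Q}) \bx H(\ov{Y}) \to H(\ov{Q} \bx \ov{Y}) \]
for complexes of $\ov{\cA}$-modules.
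The terms of $\ov{Q}$ are projective in $\cT$. Its cohomology $P \bx H(\kappa \star \kappa)$ is projective by Lemma \ref{lem:center}, because $\kappa \star \kappa$ is central.
So $\ov{Q}$ is homotopy equivalent to a sum of complexes $\ov{B}_x(n)[i]$. For these the K\"unneth map is invertible, since $B_x \bx -$ is exact.
\end{proof}

\begin{lemma}\label{lem:bialgebra}
The object $T = H(\kappa \star \kappa)$ is a connected graded Hopf algebra in $\cZ(\cT)$, with the Koszul sign rule.
\end{lemma}
\begin{proof}
Give each $\kappa^{\star n}$ the braided tensor product algebra structure in $\cZ(D)$. Then each $H(\kappa^{\star n})$ is an algebra. Define
\[ \Delta = \theta_\kappa^{-1} \circ H(\kappa \star \eta \star \kappa) : T \to T \bx T, \qquad\qquad \varepsilon = H(\mu) : T \to \kappa. \]
These are morphisms of central objects.

Since $\kappa$ is commutative, $\mu$ is an algebra homomorphism, and so is $\kappa \star \mu \star \kappa$. The map $T \bx T \to H(\kappa^{\star 4})$ is an algebra homomorphism because $H$ is lax braided.
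So $\theta_\kappa$ is an algebra isomorphism, and $\Delta$ and $\varepsilon$ are algebra homomorphisms.

Two applications of Lemma \ref{lem:kunneth} identify $T \bx T \bx T$ with $H(\kappa^{\star 4})$. Under this identification, both $(\Delta \bx \id)\Delta$ and $(\id \bx \Delta)\Delta$ become $H(\kappa \star \eta \star \eta \star \kappa)$.
Under $\theta_\kappa$, the maps $\varepsilon \bx \id$ and $\id \bx \varepsilon$ become $H(\mu \star \kappa)$ and $H(\kappa \star \mu)$. So the counit axioms follow from the unit axioms for $\kappa$.

Finally, $T$ is non-negatively graded, and its degree $0$ part is the unit $\kappa \bx \kappa = \kappa$. The usual recursion therefore gives an antipode.
\end{proof}

\begin{lemma}\label{lem:class}
The central element $[\kappa] \in \cH$ acts on $E \in \Irr(\cc)$ by $(1-v^2)^r v^{2a} s_E/f_E$.
\end{lemma}
\begin{proof}
Let $\kappa_E$ be the scalar by which $[\kappa]$ acts on a simple module $E$. Take $x,w \in \cc$, and put $h = C_{x^{-1}}C_w$.
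By Lemma \ref{lem:blb}, $\ov{B}_x \cong \bigoplus_{d \in \cD} (B_x \bx L_d \bx B_d)(-2a)$ in $\cT$. Evaluating on $B_w$ and using \eqref{eq:day} and (J3), we get
\[ \gdim \Hom^\bullet_{\ov{\cA}}(B_w,B_x) = v^{2a}\, \tau_J(\phi(h)). \]
Verdier duality is a contravariant monoidal equivalence of $\cA$ which fixes each $B_y$, so it preserves $\cI$. We may therefore exchange $w$ and $x$ on the left side. By \eqref{eq:hom} applied to $\ov{B}_w$, that side equals $(1-v^2)^{-r}\tau(h[\kappa])$. Hence
\[ \sum_E \frac{\kappa_E\, \chi_E(h)}{s_E} = (1-v^2)^r v^{2a} \sum_{E \in \Irr(\cc)} \frac{\chi_E(h)}{f_E}. \]

Let $E \in \Irr(\cc')$ with $\cc' \neq \cc$. If $\cc \not\preceq \cc'$, then $\chi_E(h) = 0$. Otherwise $C_y[\kappa] = 0$ for all $y \in \cc'$, and so $\kappa_E = 0$. Thus only $\Irr(\cc)$ contributes on the left.

For $x \in \cc$ we have $v^a\phi(C_x) \in t_x + vJ[v]$. So the elements $\phi(h)$ span $\C(v) \otimes J$ as $x$ and $w$ vary. The lemma follows from the linear independence of characters.
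\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Put $T_i = H^{-i}(\kappa \star \kappa)$, and define $\fB_{i,j} \in \cZ(\cJ)$ by
\[ \hd T_i = \bigoplus_j \fB_{i,j}(-j). \]
By Lemmas \ref{lem:center} and \ref{lem:bialgebra}, $\fB$ is a Hopf algebra, and its part of homological degree $0$ is $U$. By Lemma \ref{lem:gldim}, $\kappa \star \kappa$ is a bounded complex of finite-dimensional modules. So $\fB$ has finite length.

Let $Q$ be the minimal projective resolution of $\ov{B}_x$. It is a summand of $K \star B_x$, where $K$ resolves $\kappa$, so its terms lie in cells $\succeq \cc$.
Then $\ov{Q}$ is a minimal complex of projectives in $\cT$. Its cohomology objects $T_i \bx B_x$ are projective, so its differential is zero and $\ov{Q}{}^{-i} \cong T_i \bx B_x$.
By Lemma \ref{lem:center}, for $y \in \cc$ the multiplicity of $B_y(-j)$ in $Q^{-i}$ is the coefficient of $t_y$ in $[\fB_{i,j}]t_x$. This proves (2).
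By \eqref{eq:positive}, this multiplicity vanishes for $j < i$, which completes (1).

It also follows that the coefficient of $C_y$ in $[\kappa]C_x = [Q]$ is the coefficient of $t_y$ in $\beta t_x$. By (J3), $\beta = \phi([\kappa])$. Now (3) is Lemma \ref{lem:class}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hook}]
The algebra $\C \otimes J$ is simple, and hence so is each $\C \otimes t_dJt_d$. The latter has a one-dimensional representation, the Frobenius--Perron dimension, so it is $\C$.
Thus $\cJ$ is a category of matrices of vector spaces. Its center is the category of vector spaces, and $f_E = 1$.

So $\fB$ is a finite-dimensional connected Hopf superalgebra over $\C$. A nonzero even primitive element would generate a polynomial ring, so there is none. The same applies to the dual of $\fB$, so $\fB$ is generated by odd elements.
If some supercommutator of two generators were nonzero, then one of least degree would be an even primitive element. Hence $\fB$ is supercommutative, and it is an exterior algebra by Hopf's theorem \cite{MM}.

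Let $j_1, \dots, j_m$ be the internal degrees of its generators. Theorem \ref{thm:hopf}(3) gives
\[ \prod_{k=1}^m (1-v^{j_k}) = (1-v^2)^r v^{2a} s_E. \]
The Laurent polynomial $s_E$ takes the value $|W|/\dim E$ at $v = 1$, so $m = r$. Comparing orders of vanishing at $v = -1$ shows that every $j_k$ is even.
\end{proof}

The top degree of $\fB$ is controlled by Serre duality. Let $\FT = \Delta_{w_0} \star \Delta_{w_0}$ be the full twist, normalized as in \cite{San}.

\begin{proposition}\label{prop:serre}
Let $-k$ be the lowest degree in which $\FT^{-1} \star \ov{P}$ has nonzero cohomology. Then the top homological degree of $\fB$ is $r + k$.
\end{proposition}
\begin{proof}
The case $I = \varnothing$ of \cite[Theorem 3.1]{San}, together with rigidity, says that the graded Hom complex from $X$ to $Y$ is $R$-dual to the one from $\FT \star Y$ to $X$.
When their cohomology is finite-dimensional, local duality over $R$ turns this into
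\[ \Hom(X,Y)^* \cong \Hom(Y, \FT^{-1} \star X(-2r)[r]). \]
Put $Z = \FT^{-1} \star \ov{P} \in \cM_\cc$. By Theorem \ref{thm:hopf}(2), $\fB$ is nonzero in homological degree $i$ exactly when $\Hom^\bullet(L_y, Z[r-i]) \neq 0$ for some $y \in \cc$.

This space vanishes for $i > r+k$. For $i = r+k$, it is nonzero whenever a shift of $L_y$ lies in the socle of $H^{-k}(Z)$. Such a $y$ satisfies $y \preceq \cc$.
If $y \notin \cc$, then $L_y$ is killed by all $B_z$ with $z \succeq \cc$. Then $Z^\vee \star L_y = 0$, and there are no nonzero maps from $L_y$ to shifts of $Z$. Hence $y \in \cc$.
\end{proof}

\section{Fomin--Kirillov Algebras}

In this section $W$ has type $G_2$, $F_4$, or $E_8$, and $n$ is $3$, $4$, or $5$ respectively. We let $\cc$ be the cell with Lusztig group $S_n$, and $E$ its special representation.
The tables of generic degrees in \cite[Chapter 13]{Car} give the following, where $\Phi_m$ is the $m$th cyclotomic polynomial in $q = v^2$.
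\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c}
W & n & r & a & E & s_E \\ \hline
G_2 & 3 & 2 & 1 & \phi_{2,1} & 6\, q^{-1}\, \Phi_6 \\
F_4 & 4 & 4 & 4 & \phi_{12,4} & 24\, q^{-4}\, \Phi_4^2 \Phi_6^2 \\
E_8 & 5 & 8 & 16 & \phi_{4480,16} & 120\, q^{-16}\, \Phi_3^4 \Phi_4^4 \Phi_6^4 \Phi_{10}^2
\end{array}
\]

Bezrukavnikov, Finkelberg, and Ostrik \cite{BFO} proved that $\cJ$ is the category of $S_n$-equivariant vector bundles on $Y \times Y$, for a finite $S_n$-set $Y$.
So we may fix a braided equivalence between $\cZ(\cJ)$ and the category of Yetter--Drinfeld modules over $S_n$.
The special representation is the Perron--Frobenius constituent of each left cell module of $J$ \cite{Lu3}. Therefore the class of a Yetter--Drinfeld module acts on $E$ by its dimension.

We write $\fN(V)$ for the Nichols algebra of a braided vector space $V$.

\begin{theorem}\label{thm:fk}
Put $V = \fB_{1,2}$, with the braiding that includes the Koszul sign.
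\begin{enumerate}
\item As a braided vector space, $V$ is a Yetter--Drinfeld module $\bigoplus_{g \in O} V_g$ over $S_n$, where each $V_g$ is a line on which $g$ acts by $-1$. Here $O$ is the class of transpositions, or possibly the class of $4$-cycles when $n = 4$.
\item The algebra $\fN(V)$ is finite-dimensional, and its Hilbert series divides $p_n$.
\item We have $\fB \cong \fN(V)$. In particular, $\fB_{i,j} = 0$ unless $j = 2i$, and $\sum_i t^i\dim \fB_{i,2i} = p_n(t)$.
\end{enumerate}
\end{theorem}

For $n = 3$ there is one module as in (1), and it gives $\cE_3$. For $n = 4,5$ there are two supported on transpositions. One gives $\cE_n$, and the other is its cocycle twist \cite{Ven}. So Theorem \ref{thm:fk} implies Theorem \ref{thm:intro_fk}.

For a finite-dimensional bigraded space $M$, put $F_M(v) = \sum_{i,j} (-1)^i v^j \dim M_{i,j}$. Theorem \ref{thm:hopf}(3) and the table give
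\begin{equation}\label{eq:euler}
F_\fB(v) = p_n(-v^2).
\end{equation}
We will use three properties of the polynomials \eqref{eq:pn}. The coefficient of $t$ in $p_n$ is $\binom{n}{2}$. We have $p_n(1) \neq 0$. The order of vanishing of $p_n$ at $t = -1$ is $r$, which is less than $\binom{n}{2}$.

To absorb the Koszul sign, we regard $\fB$ as a Hopf algebra in Yetter--Drinfeld modules over $S_n \times \Z/2$.

\begin{lemma}\label{lem:divides}
Let $M \subseteq \fB$ be a bigraded subobject consisting of primitive elements. Then $\fN(M)$ is finite-dimensional. The bigraded Hilbert series of $\fB$ is that of $\fN(M)$ times a polynomial with non-negative coefficients. In particular, $F_{\fN(M)}$ divides $F_\fB$.
\end{lemma}
\begin{proof}
The subalgebra $\fB'$ generated by $M$ is a Hopf subalgebra, and $\fN(M)$ is a Hopf quotient of $\fB'$.
A finite-dimensional Hopf algebra in Yetter--Drinfeld modules over a finite group is free over any Hopf subalgebra \cite{Sch}. In the connected graded case, a homogeneous basis can be chosen.
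Apply this to $\fB' \subseteq \fB$ and to $\fN(M)^* \subseteq (\fB')^*$.
\end{proof}

\begin{lemma}\label{lem:low}
We have $\fB_{1,1} = \fB_{2,2} = 0$. The space $V$ is primitive, and $\dim V = \binom{n}{2}$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:hopf}(1), the coefficient of $v$ in $F_\fB$ is $-\dim \fB_{1,1}$. It is zero by \eqref{eq:euler}.
So $V$ and $\fB_{2,2}$ lie in the lowest positive internal degree, and they are primitive. The coefficient of $v^2$ gives $\dim V - \dim \fB_{2,2} = \binom{n}{2}$.

Suppose that $\fB_{2,2}$ has a simple subobject $M$, supported on the conjugacy class of $g \in S_n$. Its homological degree is even, so its braiding carries no extra sign.
The algebra $\fN(M)$ is finite-dimensional, and $g$ is inverted by an involution of $S_n$. By \cite[Lemma 2.2]{AZ}, these two facts force $g$ to act on $M_g$ by $-1$. (When $g^2 = e$ this is immediate, since a vector with self-braiding $1$ generates a polynomial ring.)

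Choose $0 \neq x \in M_g$, and a linear form on $M$ which is supported on $M_g$ and equals $1$ on $x$. Let $\partial$ be the corresponding skew derivation of $\fN(M)$. Then
\[ x^2 = 0 \qquad\text{and}\qquad \partial(xy) + x\,\partial(y) = y \quad\text{for all } y \in \fN(M). \]
So left multiplication by $x$ is an exact differential, and the Hilbert series of $\fN(M)$ vanishes at $-1$. Thus $F_{\fN(M)}$ vanishes at $v^2 = -1$.
By Lemma \ref{lem:divides} and \eqref{eq:euler}, this gives $p_n(1) = 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fk}]
The generators of $\fN(V)$ have bidegree $(1,2)$. So $F_{\fN(V)}$ is the Hilbert series of $\fN(V)$ evaluated at $t = -v^2$. Part (2) now follows from Lemmas \ref{lem:divides} and \ref{lem:low} and from \eqref{eq:euler}.

For (1), let $A$ be the largest abelian normal subgroup of $S_n$. It is $\Z/3$, $(\Z/2)^2$, or trivial.
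Suppose that $V$ is supported on $A$. Then its braiding is of diagonal type. The self-braiding of a basis vector is $-\zeta$, where $\zeta^3 = 1$ or $\zeta^2 = 1$.
It cannot be $1$, because $\fN(V)$ is finite-dimensional. So it has order $2$ or $6$.
By Kharchenko's PBW theorem \cite{Kha}, the Hilbert series of $\fN(V)$ is a product of polynomials, with a factor $[2]$ or $[6]$ for each basis vector.
It therefore vanishes at $t = -1$ to order at least $\binom{n}{2} > r$. This contradicts (2).

So the support of $V$ contains a conjugacy class $O$ outside $A$. The sizes of such classes are
\[ 3 \ \text{ in } S_3, \qquad 6,6,8 \ \text{ in } S_4, \qquad 10,15,20,20,24,30 \ \text{ in } S_5. \]
Since $\dim V = \binom{n}{2}$, we have $|O| = \binom{n}{2}$, and $V = \bigoplus_{g \in O} V_g$ with each $V_g$ a line. Thus $O$ is as stated.
It consists of odd permutations, so the Koszul sign can be absorbed by twisting the action on $V$ by the sign character. After this twist, $g$ acts on $V_g$ by $-1$, again by \cite[Lemma 2.2]{AZ}. This proves (1).

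For (3), we use that every braided vector space as in (1) has a Nichols algebra with Hilbert series $p_n$. See \cite{FK, MS, AG, Ven} and the tables in \cite{GHV}.
Elements of top internal degree in $\fB$ are integrals, so they span a line. They cannot cancel in $F_\fB$.
By \eqref{eq:euler}, the top internal degree of $\fB$ is therefore $2\deg p_n$, the same as that of $\fN(V)$.
So the cofactor in Lemma \ref{lem:divides} is concentrated in internal degree $0$, and it equals $1$. Hence $\fB$ has the same dimension as its subquotient $\fN(V)$, and the two are isomorphic.
\end{proof}

\begin{remark}
Parts (1) and (2) do not use the known Hilbert series. Together with the twist equivalence of \cite{Ven}, they prove that both Nichols algebras attached to the transpositions of $S_5$ are finite-dimensional, of dimension at most $p_5(1) = 8294400$.
\end{remark}

\begin{remark}
The degrees of $p_3$, $p_4$, and $p_5$ are $4$, $12$, and $40$, and each equals $r + 2a$. By Proposition \ref{prop:serre}, the term $r$ comes from local duality over $R$, and the term $2a$ comes from the full twist.
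\end{remark}

\end{document}
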